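\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sH}{\mathcal H}
\newcommand{\tX}{\widetilde X}
\newcommand{\bb}{b^{(2)}}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}

\title{The Atiyah and L\"uck Approximation Conjectures for Projective Threefolds via Generic Vanishing on Infinite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strong Atiyah conjecture and L\"uck's approximation conjecture for the $L^2$-Betti numbers of Galois covers of smooth projective threefolds. No soficity, linearity or residual finiteness is required of the deck group. In higher dimension, we obtain both conjectures for the second $L^2$-Betti number. The main tool is a generic vanishing theorem valid for every group: on a generically large cover of a projective $n$-fold, the $L^2$-cohomology in degree $n-1$ is supported on divisors. As an application, we prove the approximation conjecture for generically large covers in dimension at most five.
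\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

This paper concerns the values taken by the $L^2$-Betti numbers of infinite covers of complex projective manifolds, and their dependence on the cover. Given a Galois cover $\tX\to X$ of a closed manifold with group $G$, Atiyah \cite{At} defines $\bb_k(\tX)$ as the von Neumann dimension of the space of square-integrable harmonic $k$-forms, and he asks whether these numbers are rational. In general they are not \cite{Au,Gra,PSZ}, but the groups in these counterexamples contain arbitrarily large finite subgroups. Write $\Lambda(G)\subset\mathbb Q$ for the additive group generated by the numbers $1/|F|$, where $F$ runs over the finite subgroups of $G$.

\begin{conj}[Strong Atiyah Conjecture]\label{conjA}
If the finite subgroups of $G$ have bounded order, then $\bb_k(\tX)\in\Lambda(G)$. In particular, $\bb_k(\tX)$ is an integer if $G$ is torsion free.
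\end{conj}

A second problem originates in L\"uck's theorem on towers of finite covers \cite{Lu94}. Let $N_i$ and $N$ be normal subgroups of $\pi_1(X)$, of arbitrary index, with associated covers $\tX_i$ and $\tX$. We write $\tX_i\to\tX$ if every element of $N$ lies in almost all the $N_i$, and every other element lies in only finitely many of them. A decreasing chain with intersection $N$ is the basic example.

\begin{conj}[Approximation Conjecture]\label{conjL}
If $\tX_i\to\tX$, then $\bb_k(\tX_i)\to\bb_k(\tX)$.
\end{conj}

We refer to \cite[Chapters 10 and 13]{Lu02} for background. Both problems have mostly been approached one class of groups at a time. Conjecture \ref{conjA} holds, for instance, for Linnell's class \cite{Li}, for locally indicable groups \cite{JL}, and, by very recent work, for torsion free hyperbolic groups \cite{BMM}. Conjecture \ref{conjL} holds for sofic deck groups, where it follows from the determinant conjecture \cite{Sc,ES}. However, non-sofic groups are now known to exist (\emph{cf}. \cite{FF}), and a counterexample to the determinant conjecture has been announced \cite{OA1}.

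Here we restrict the manifold and leave the group arbitrary. For projective surfaces, both conjectures follow from the fibration theorems for $L^2$ one-forms of Gromov \cite{Gr89}, Arapura--Bressler--Ramachandran \cite{ABR} and Napier--Ramachandran \cite{NR}, together with the Euler characteristic formula. In dimension three this argument leaves $\bb_2$ undetermined. Our main results settle this case.

\begin{thm}\label{main1}
Conjecture \ref{conjA} holds for all Galois covers of smooth complex projective varieties of dimension at most three. In arbitrary dimension, it holds for $k\leq 2$.
\end{thm}

Recall that a cover $\tX$ is \emph{generically large} if no compact subvariety of positive dimension passes through a very general point of $\tX$.

\begin{thm}\label{main2}
Conjecture \ref{conjL} holds for all Galois covers of smooth complex projective varieties of dimension at most three. In arbitrary dimension, it holds for $k\leq 2$. Moreover, it holds for all $k$ if $\dim X\leq 5$ and $\tX$ is generically large.
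\end{thm}

Every finitely generated group is a deck group in dimension three, being a quotient of a surface group. Furthermore, the complex structure is essential. The kernel dimension of any matrix over $\Z G$ is the second $L^2$-Betti number of a $G$-cover of a closed smooth six-manifold, obtained as the boundary of a thickened $2$-complex. Our theorems say nothing about such general matrices, and we do not settle either conjecture for all projective varieties of dimension at least four.

Both results rest on the following statement, which holds in every dimension. We denote by $\sH^k$ the space of $L^2$ harmonic $k$-forms.

\begin{thm}\label{main3}
Let $\tX$ be a generically large Galois cover of a smooth projective variety $X$ of dimension $n\geq 2$. If $\beta\in\sH^{n+1}(\tX)$ restricts to the zero class on the induced cover of a desingularization of each prime divisor of $X$, then $\beta=0$. Dually, the Gysin images from these covers span a dense subspace of $\sH^{n-1}(\tX)$.
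\end{thm}

For free abelian deck groups, results of this kind belong to the generic vanishing theory of Green and Lazarsfeld \cite{GL}. The $L^2$-vanishing theorems of Gromov \cite{Gr91} and Jost--Zuo \cite{JZ} require a K\"ahler form with a primitive of controlled growth. Closest to Theorem \ref{main3} is the work of Deng and Wang \cite{DW}, who prove the vanishing of the $L^2$-cohomology of type $(n,q)$, $q>0$, when $\pi_1(X)$ has a generically large linear representation. We use no representation, and we do not assume that the compact subvarieties of $\tX$ can be contracted. Indeed, the Shafarevich conjecture is reported to fail already for surfaces \cite{OA2}.

For threefolds, Theorem \ref{main3} leads to an explicit formula.

\begin{cor}\label{maincor}
If $\tX$ is a generically large $G$-cover of a smooth projective threefold, then
\[
\bb_2(\tX)\;=\;\sum_Z\frac1{|G_Z|},
\]
where $Z$ runs over the $G$-orbits of compact prime divisors of $\tX$, and $G_Z$ is the stabilizer. If $\tX$ is the universal cover, then $\bb_2(\pi_1(X))=0$.
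\end{cor}

In Section \ref{secweight}, we construct a singular weight along the diagonal of $(\tX\times\tX)/G$. In Section \ref{secvan}, we use it to apply the Hodge--Riemann relations to the kernel of the harmonic projector, and we prove Theorem \ref{main3}. Sections \ref{secdiv} and \ref{secfib} compute $\bb_2$ for threefolds, and Section \ref{secproofs} contains the proofs of Theorems \ref{main1} and \ref{main2}.

\section{$L^2$-Cohomology and Shafarevich Maps}\label{secprel}

We collect here the standard facts that we need; see \cite{Lu02,Gr91,Di} for $L^2$-cohomology and \cite{Dem} for currents. Covers of $X$ are connected, while induced covers of other varieties need not be. We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{$L^2$-Hodge Theory}

On a complete K\"ahler manifold, $\sH^k$ is identified with reduced $L^2$-cohomology, and the word \emph{class} refers to this cohomology. The harmonic projection preserves bidegrees and gives the representative of least norm. The Lefschetz decomposition and the Hodge--Riemann relations hold for harmonic forms.

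If $G$ acts properly and cocompactly by isometries, then $\bb_k=\dim_G\sH^k$ can also be computed from $\ell^2$ cellular cochains. Hence Poincar\'e duality, the weak Lefschetz theorem and the blow-up formula hold. Moreover, $\sum(-1)^k\bb_k$ equals $\chi^{(2)}=\sum_\sigma(-1)^{\dim\sigma}/|G_\sigma|$, the sum being over the orbits of cells. Equivariant proper holomorphic maps induce pull-back and Gysin maps, and pull-back by a surjective map is injective. If $G$ is infinite, then $\sH^0=0$, and there is no non-zero finite dimensional invariant space of $L^2$ forms.

If $\tX_i\to\tX$, then balls of any fixed radius in $\tX_i$ and $\tX$ are identified for large $i$. Thus, for a fixed matrix $A$ over $\C[\pi_1(X)]$, the spectral measures of $A^*A$ converge weakly. This gives the inequalities
\begin{equation}\label{semi}
\liminf\,\rk_{G_i}A\;\geq\;\rk_GA,\qquad\limsup\,\bb_k(\tX_i)\;\leq\;\bb_k(\tX),
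\end{equation}
where $G_i$ is the group of $\tX_i$ and $\rk$ is the von Neumann rank.

\subsection{The Shafarevich Map}

By Campana \cite{Ca94} and Koll\'ar \cite{Ko}, a Galois cover of a projective manifold $X$ determines an almost holomorphic fibration $X\dashrightarrow S$, whose very general fibers lift to maximal compact connected analytic subsets of $\tX$. We set $\sd(\tX)=\dim S$. A very general complete intersection of dimension at most $\sd(\tX)$ inherits a generically large cover.

\begin{lem}\label{lemshaf}
After blowing up $X$ along smooth centers, there is a proper equivariant surjection $f\colon\tX\to\Sigma$ with connected fibers onto a K\"ahler manifold of dimension $\sd(\tX)$, on which $G$ acts properly, cocompactly and isometrically. No compact subvariety of positive dimension passes through a very general point of $\Sigma$.
\end{lem}

\begin{proof}
Choose $S$ smooth and such that the normalized graph $X'\to S$ is equidimensional. Let $W$ be a small ball around a point of $S$, and let $W^0$ be the complement of the discriminant. The image $H\subset G$ of $\pi_1(X'_W)$ is also the image of $\pi_1(X'_{W^0})$, by normality. Hence $H$ is an extension of a quotient of $\pi_1(W^0)$ by the finite image of the group of a general fiber. A local multisection shows that a finite index subgroup of $\pi_1(W^0)$ dies in this quotient, so $H$ is finite.

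Therefore the fibers of $\tX'\to S$ have compact connected components, and the Stein factorization exists. We take for $\Sigma$ an equivariant resolution of its base, which is locally finite over $S$, and we resolve the indeterminacies of $\tX\dashrightarrow\Sigma$ equivariantly. The last claim follows from the maximality of the fibers.
\end{proof}

\section{Weights Along the Diagonal}\label{secweight}

In this section and the next, $\tX$ is generically large and $n\geq2$. We set
\[
M\;=\;(\tX\times\tX)/G .
\]
This is a cover of $X\times X$ which contains a compact diagonal $\Delta\simeq X$. The fibers of each projection $p_1,p_2\colon M\to X$ are copies of $\tX$. Fix a very ample line bundle $L$ with a metric whose curvature $\omega$ is a K\"ahler form. For an integer $k\geq1$, we put
\[
\omega_i=p_i^*\omega,\qquad\Omega=\omega_1+k\omega_2,\qquad\nu=\omega_2^n\Big/\int_X\omega^n .
\]
The letter $C$ denotes positive constants that depend only on $(X,L,\omega)$.

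\begin{prop}\label{propweight}
For every large $k$, there exist a modification $B\to M$ which is an isomorphism outside a compact set, an effective $\R$-divisor $E=\sum a_jE_j$ on $B$ with compact simple normal crossing support, and a compactly supported function $\varphi\leq0$ such that $dd^c\varphi=[E]+\eta$ with $\eta$ smooth, and the following hold.
\begin{itemize}
\item[(i)] The forms $\Omega_s=\Omega+s\eta$ are K\"ahler for $0<s\leq2$.
\item[(ii)] Each $E_j$ either maps onto $\Delta$, or dominates $X$ under neither $p_1$ nor $p_2$.
\item[(iii)] $\int_E\Omega_1^{2n-1}\leq Ck^{2n}$.
\item[(iv)] $e:=\int_E\nu\wedge\eta^{n-1}\geq k^n/C$.
\end{itemize}
\end{prop}

The point is that $C$ does not depend on the compact subvarieties of $\tX$, over which we have no control.

\subsection{Bergman Functions}

Let $Y$ be a cover of dimension $d$ of a projective manifold, and let $\mathcal L$ be the pull-back of a positive line bundle, whose curvature serves as the K\"ahler form. Set $K=\sum|\sigma_j|^2$, for an orthonormal basis $\{\sigma_j\}$ of $H^0_{(2)}(Y,\mathcal L^m)$. By the diagonal expansion of Ma and Marinescu in bounded geometry \cite{MM}, we have $m^{-d}K\to1$ uniformly in $C^2$ as $m\to\infty$.

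Suppose that $m$ is large and that $V\subset H^0_{(2)}(Y,\mathcal L^m)$ is closed of finite codimension $N$. Given an orthonormal basis $s_1,\dots,s_N$ of $V^\perp$, we set
\begin{equation}\label{defw}
w\;=\;K^{-1}\sum|s_i|^2 .
\end{equation}
By the Cauchy estimates, $w$ and its derivatives are integrable and tend to zero at infinity. In particular, \emph{the base locus $\{w=1\}$ of $V$ is compact}. The next lemma is a variant of the results on jets of Koll\'ar \cite{Ko} and Takayama \cite{Ta}.

\begin{lem}\label{lemjets}
Let $z_1,z_2$ be distinct points of a fiber $p_2^{-1}(y)\simeq\tX$ that lie on no compact subvariety of positive dimension of this fiber. If $m$ is large, then the $L^2$ sections of $L^m\boxtimes L^m$ on $M$ realize all pairs of jets along the fiber at $z_1$ and $z_2$. The bound on $m$ is independent of the points and of the order of the jets.
\end{lem}

\begin{proof}
Fix a large $m_1$. The $L^2$ sections of $L^{m_1}$ on $\tX$ that vanish to order $j$ at $z_1,z_2$ have compact base locus, so both points are isolated in it. These sections define a semipositive singular metric on $L^{m_1}$, bounded below by a multiple of the smooth one, with isolated poles of order at least $j$ at the two points. If $L^{m-m_1}\otimes K_X^{-1}$ is ample, H\"ormander's estimates give $L^2$ sections of $L^m$ with prescribed jets of order $j-n$. Finally, these sections extend from the fiber to $M$, by the same estimates with the pull-back of a weight having a pole $n\log|y'-y|^2$ at $y$.
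\end{proof}

\subsection{Proof of Proposition \ref{propweight}}

The sheaf of differential operators of order at most one on $L^l$ is independent of $l>0$. Choose $a$ so that its twist by $L^a$ is globally generated. Then $T_X^*$ embeds in $(L^a)^{\oplus n}$. Let $V(l,r)$ be the space of $L^2$ sections of $L^m\boxtimes L^l$ on $M$ that vanish to order at least $r$ along $\Delta$. By Taylor expansion along $\Delta$, its codimension satisfies
\begin{equation}\label{codim}
N(l,r)\;\leq\;\binom{r+n-1}{n}\,h^0(X,L^{m+l+ar}).
\end{equation}
Fix a small rational number $\delta>0$ such that
\begin{equation}\label{delta}
\big(1+(a+1)\delta\big)^n\;<\;(1+2^{-n})\big(1-(a+1)\delta\big)^n .
\end{equation}
Let $k\geq1/\delta$, let $m$ be large and divisible depending on $k$, and set $r=\delta km\geq m$. We denote by $R$ the compact base locus of $V=V(km,r)$.

\medskip\noindent\emph{Step 1: $\Delta$ is the only component of $R$ that dominates a factor.}
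Let $Z$ be a component that dominates, say, under $p_2$. The fibers of $p_1|_Z$ are compact subvarieties of $\tX$ whose images sweep out $X$, so the general one is finite. Hence $\dim Z=n$, and both projections of $Z$ are dominant and generically finite.

Suppose that $Z\neq\Delta$. We differentiate in the second variable, as in Ein--K\"uchle--Lazarsfeld \cite{EKL}. Set $l=km-ar$. Compositions of $r$ global operators as above map $V(l,2r)$ into $V$, and they generate all operators of order at most $r$ in the second variable. Since $Z$ is generically a graph over the first variable, the sections in $V(l,2r)$ vanish to order at least $r$ along $Z$.

Choose a very general $z\in Z$, and set $y=p_2(z)$. By Lemma \ref{lemjets}, there are
\[
q\;=\;\binom{2r+n-1}{n}+\binom{r+n-1}{n}
\]
sections $\sigma_i$ of $L^m\boxtimes L^m$ whose fiberwise jets, of order $<2r$ at $\Delta\cap p_2^{-1}(y)$ and of order $<r$ at $z$, are linearly independent. Independence persists on nearby fibers. Thus, if $t_i\in H^0(X,L^{l-m})$ and $\sum p_2^*t_i\cdot\sigma_i\in V(l,2r)$, then all the $t_i$ vanish. It follows that $q\,h^0(X,L^{l-m})\leq N(l,2r)$. For large $m$, this contradicts \eqref{codim} and \eqref{delta}.

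\medskip\noindent\emph{Step 2: the degree of the base locus.}
Let $B\to M$ be a log resolution of the base ideal $\mathfrak b$ of $V$, obtained by blowing up smooth centers over $R$. Write $\mathfrak b\,\sO_B=\sO_B(-mA)$ and $d=2n$. With $w$ as in \eqref{defw} for $\mathcal L=L\boxtimes L^k$, we set
\[
\psi=\tfrac1m\log(1-w),\qquad\sigma=\Omega+\tfrac1m\,dd^c\log K,\qquad\sigma'=\sigma+dd^c\psi-[A].
\]
The forms $m\sigma$ and $m\sigma'$ are the Fubini--Study forms of the complete system and of $V$. They are smooth and semipositive on $B$, and $\sigma$ is as close to $\Omega$ as we like.

Near a point outside $R$, lift the map given by the complete system to
\[
F(z)=e_0+\sum z_je_j+O(|z|^2),
\]
with $e_0,\dots,e_d$ orthonormal and $\langle F,e_0\rangle=1$. We have $w=|\Pi F|^2/|F|^2$ for an orthogonal projection $\Pi$ of rank $N=N(km,r)$. At $z=0$ we find
\[
\frac{\sigma'^d}{\sigma^d}\;=\;\frac{\det\big(\langle(1-\Pi)e_i,e_j\rangle\big)}{(1-w)^{d+1}}\;\geq\;1-\sum_{j=0}^d|\Pi e_j|^2\;=\;1-(d+1)w-\sum_{j=1}^d\partial_j\bar\partial_jw .
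\]
The last sum is the Laplacian of $w$ for $m\sigma$, so it integrates to zero. By Stokes' theorem and \eqref{codim}, we conclude that
\begin{equation}\label{deficit}
\sum_{i=0}^{d-1}\int_A\sigma^i\wedge\sigma'^{\,d-1-i}=\int_B(\sigma^d-\sigma'^d)\leq(d+1)\int_Mw\,\sigma^d\leq\frac{CN}{m^d}\leq Ck^{2n}.
\end{equation}
All the terms on the left are non-negative.

\medskip\noindent\emph{Step 3: the weight.}
Since $\psi\to0$ in $C^2$ at infinity, there is a cut-off function $\rho$, equal to one near $R$, with $dd^c(\rho\psi)\geq-2\Omega$. There is also a compactly supported function $\psi'\leq0$, with logarithmic poles along an effective exceptional divisor, such that the smooth part of $\Omega+\epsilon\,dd^c\psi'$ is K\"ahler on $B$ for all small $\epsilon>0$. We set $\varphi=\rho\psi/8+\epsilon\psi'$. Then (i) holds, and (ii) follows from Step 1.

By continuity, it suffices to check (iii) and (iv) for $\epsilon=0$. In this case $E=A/8$, and $\Omega_1$ is cohomologous to $(7\sigma+\sigma')/8$, so (iii) follows from \eqref{deficit}. On a general fiber of $p_2$, the ideal $\mathfrak b$ is cosupported at one point, and it lies in the $r$-th power of the maximal ideal. Its multiplicity is $(8m)^ne$, whence $e\geq(\delta k/8)^n$.\qed

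\section{Generic Vanishing for Arbitrary Groups}\label{secvan}

We now prove Theorem \ref{main3}. The use of a potential concentrated along the diagonal goes back to Demailly and P\u aun \cite{DP}. The metrics $\omega'$ below are of the type that occurs in the degeneration to the normal cone (\emph{cf}. \cite{RW}).

\subsection{The Kernel of the Projector}

The forms $\beta$ that satisfy the hypothesis of the theorem make up a closed invariant subspace, which is compatible with the Hodge decomposition. They pull back to the zero class under every non-surjective map from a compact K\"ahler manifold to $X$, because such a map factors through a desingularized divisor after a surjective base change. Moreover $\omega\wedge\beta=0$, since $\beta$ restricts to zero on a hyperplane section. Thus $\beta=\omega\wedge\alpha$, with $\alpha\in\sH^{n-1}(\tX)$ primitive.

Let $\mathcal A$ be the space of these forms $\alpha$ of a fixed bidegree, and set $\kappa=\dim_G\mathcal A$. We must show that $\kappa=0$. The inner product on $\mathcal A$ is a constant of modulus one times $\int\omega\wedge\alpha\wedge\overline{\alpha'}$. For an orthonormal basis $\{\alpha_i\}$, the kernel
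\[
u(x,y)\;=\;\sum_i\alpha_i(x)\wedge\overline{\alpha_i(y)}
\]
is a smooth closed $L^2$ form on $M$, and $\omega_1^2\wedge u=\omega_2^2\wedge u=0$. We define
\[
P=(\omega_1-k\omega_2)\wedge u,\qquad c=\int_\Delta P .
\]
Then $P$ is closed of type $(n,n)$, and
\begin{equation}\label{propP}
\Omega\wedge P=0,\qquad\Big|\int_MP\wedge\overline P\Big|=2k\kappa,\qquad|c|=(k-1)\kappa .
\end{equation}

\begin{lem}\label{lemrestr}
On each $E_j$, the forms $P$ and $c\nu$ are cohomologous.
\end{lem}

\begin{proof}
This is clear if $E_j$ maps onto $\Delta$. Otherwise $\nu$ vanishes on $E_j$. Let $h_1,h_2\colon\widetilde E_j\to\tX$ be the two maps from the induced cover, and let $\gamma$ be a closed $(2n-2)$-form on $E_j$. Consider the bounded equivariant operators on $\mathcal A$ given by
\[
S\alpha=\gamma\wedge h_1^*(\omega\wedge\alpha),\qquad S'\alpha=*\,h_2^*\alpha .
\]
Up to sign, $\int_{E_j}\gamma\wedge\omega_1\wedge u$ equals $\tr_G(SS'^*)=\tr_G(S'^*S)$. But $S'^*S=0$, since $S\alpha$ has zero class by Proposition \ref{propweight} (ii) and $S'\alpha$ is co-closed. By Poincar\'e duality, $\omega_1\wedge u$ is exact on $E_j$. The same argument applies to $\omega_2\wedge u$.
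\end{proof}

Since $\eta$ represents $-E$ with compact supports, the lemma and Poincar\'e duality give
\begin{equation}\label{etaP}
\eta\wedge P=c\,\eta\wedge\nu\ \text{ in }H^{2n+2}_c(B,\C),\qquad\int_BP\wedge\eta^n=-ce .
\end{equation}

\subsection{Two Norm Estimates}

Let $0<t<1/2$. Choose a smooth non-decreasing function $s_0\colon\R\to[t,1]$ which equals $t$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For large $T$, we define on $B$
\[
s=s_0(\varphi+T),\qquad\Xi=ds\wedge d^c\varphi\geq0,\qquad\omega'=\Omega+s\eta+\Xi=\Omega_s+\Xi .
\]
Then $\omega'=\Omega_t+d\big((s-t)d^c\varphi\big)$ is a complete K\"ahler form. Norms are taken with respect to $\omega'$ unless stated otherwise. Since $\Omega_0$ and $\Omega_2$ are semipositive, we have
\begin{equation}\label{compare}
\Omega\leq2\Omega_s,\qquad\pm t\eta\leq\Omega_s,\qquad\pm\eta\leq\Omega_1,\qquad s\Omega_1\leq\Omega_s\leq2\Omega_1 .
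\end{equation}

For a piecewise continuous function $h$ and a smooth $(2n-1,2n-1)$-form $\Psi$, we claim that
\begin{equation}\label{limit}
\lim_{T\to\infty}\int_Bh(s)\,\Xi\wedge\Psi\;=\;\int_t^1h(s)\,ds\cdot\int_E\Psi .
\end{equation}
Indeed, if $H(s)=\int_s^1h$, then $d\big(H(s)d^c\varphi\big)=H(t)[E]+H(s)\eta-h(s)\Xi$, while $H(s)d^c\varphi$ and $H(s)\eta$ tend to zero in $L^1$. Note also that the sets $\{\varphi\leq-T\}$ shrink to $E$, so the integral over them of any fixed smooth form tends to zero.

\begin{lem}\label{lemupper}
For large $T$, the class of $\omega'\wedge P$ has a representative whose squared norm is at most $C|c|^2k^{-n}t^ne$.
\end{lem}

\begin{proof}
Choose a smooth $b\colon[t,1]\to[0,t]$ with $b(t)=t$, $|b'|\leq2$, and $b=0$ on $[2t,1]$. The form $\zeta=b(s)\eta+b'(s)\Xi$ equals $t\eta+d\big((b(s)-t)d^c\varphi\big)$. By \eqref{propP} and \eqref{etaP}, the class of $\omega'\wedge P$ is represented by $c\,\zeta\wedge\nu$.

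By \eqref{compare}, we have $|\zeta|\leq C$ and $|\nu|\leq Ck^{-n}$. Since $\omega_2$ has rank at most $n$, the form $|\nu|\,\omega'^{2n}$ is a constant multiple of $\nu\wedge\omega'^n$. Therefore
\[
\|\zeta\wedge\nu\|^2\;\leq\;Ck^{-n}\int_{\{s\leq2t\}}\nu\wedge\big(\Omega_s^n+n\,\Xi\wedge\Omega_s^{n-1}\big).
\]
The form $\nu\wedge\Omega$ vanishes on every $E_j$, by Proposition \ref{propweight} (ii). Hence, by \eqref{limit}, the last integral tends to $ne\int_t^{2t}s^{n-1}ds\leq(2t)^ne$.
\end{proof}

\begin{lem}\label{lemlower}
For large $T$, the class of $\eta^n$ in $H_c^{2n}(B,\C)$ has a representative $\theta$ with $\|\theta\|^2\leq Ct^{1-n}k^{2n}$.
\end{lem}

\begin{proof}
With $b(s)=(1-s)/(1-t)$, we take
\[
\theta=\big(b(s)\eta+b'(s)\Xi\big)\wedge\eta^{n-1}.
\]
This form is supported in $\{\varphi\leq-T\}$, and its pointwise norm for the metric $\omega''=\Omega_1+\Xi$ is at most $C$. By \eqref{compare}, the eigenvalues $\lambda_i$ of $\omega''$ with respect to $\omega'$ lie in $[1/2,1/s]$. In a frame that diagonalizes both metrics, passing from $\omega''$ to $\omega'$ multiplies the $L^2$-density of $dz_I\wedge d\bar z_J$, where $|I|=|J|=n$, by
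\[
\prod_{i\in I}\lambda_i\Big/\prod_{j\notin J}\lambda_j\;\leq\;(2/s)^n .
\]
Thus
\[
\|\theta\|^2\;\leq\;C\int_{\{\varphi\leq-T\}}s^{-n}\big(\Omega_1^{2n}+2n\,\Xi\wedge\Omega_1^{2n-1}\big).
\]
By \eqref{limit}, the right hand side tends to $C\int_t^1s^{-n}ds\cdot\int_E\Omega_1^{2n-1}$. We conclude by Proposition \ref{propweight} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $Q$ be the harmonic representative of $P$ on $(B,\omega')$. It has type $(n,n)$. Write $Q=Q_0+Q_1$, where $Q_0$ is the primitive part. This decomposition is orthogonal for both the inner product and the intersection form. The Hodge--Riemann relations give $\|Q_0\|^2=|\int Q_0\wedge\overline Q_0|$, and in the middle degree we have $\|Q_1\|\leq\|\omega'\wedge Q_1\|=\|\omega'\wedge Q\|$. Since $\omega'\wedge Q$ is harmonic, \eqref{propP} and Lemma \ref{lemupper} yield
\[
\|Q\|^2\;\leq\;\Big|\int P\wedge\overline P\Big|+2\|\omega'\wedge Q\|^2\;\leq\;2k\kappa+C|c|^2k^{-n}t^ne .
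\]
On the other hand, $|c|e=|\int Q\wedge\theta|\leq\|Q\|\,\|\theta\|$ by \eqref{etaP}. We square, divide by $e^2$, and use Lemma \ref{lemlower} together with $e\geq k^n/C$. This gives
\[
|c|^2\;\leq\;Ct^{1-n}k\kappa+Ct\,|c|^2 .
\]
Now fix $t$, independently of $k$, so small that $Ct\leq1/2$. Then $(k-1)^2\kappa^2\leq Ck\kappa$ for all large $k$, so $\kappa=0$. The dual statement follows by Poincar\'e duality.
\end{proof}

For $n=2$ the hypothesis on $\beta$ is empty. By the weak Lefschetz theorem, we recover the known fact that
\begin{equation}\label{b1}
\bb_1(\tX)=0\quad\mbox{ if }\quad\sd(\tX)\geq2 .
\end{equation}

\section{Compact Divisors and the Second $L^2$-Betti Number}\label{secdiv}

The following lemma is an $\ell^2$ version of the negativity of compact curves in infinite covers studied by Campana \cite{Ca98}.

\begin{lem}\label{lemindep}
Let an infinite group $G$ act properly, cocompactly and isometrically on a connected K\"ahler manifold $(Y,\omega)$ of dimension $d\geq2$. Suppose that the compact divisors of $Y$ do not cover an open set. If $I$ is a finite union of orbits of compact prime divisors, then the class map $\cl\colon\ell^2(I)\to\sH^2(Y)$ is injective. So is the intersection matrix $(Z\cdot Z'\cdot\omega^{d-2})_{Z,Z'\in I}$, acting on $\ell^2(I)$.
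\end{lem}

\begin{proof}
Since $\sH^0=0$, every harmonic $2$-form is primitive. Hence the pairing $(\alpha,\beta)=\int\alpha\wedge\beta\wedge\omega^{d-2}$ is negative definite on real classes of type $(1,1)$, and the two statements are equivalent. For distinct prime divisors we have $(Z,Z')\geq0$, with equality only if they are disjoint.

Let $a=a_+-a_-$ be a real element of the kernel. Then $(a_+,a_+)=(a_+,a_-)\geq0$, so $a_+$ and $a_-$ lie in the kernel. If $a\geq0$ and $a_Z=0$, then $(a,Z)=0$ shows that $Z$ misses the support of $a$. Thus this support is a union of connected components $J$ of the incidence graph of $I$, and each $a|_J$ lies in the kernel. The same remarks show that a kernel element supported on $J$ has constant sign and no zeros on $J$, unless it is zero. So it is unique up to a scalar, and therefore invariant under the stabilizer of $J$. This stabilizer has finitely many orbits on $J$, and $a$ is square summable, so $J$ is finite.

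If the kernel is not zero, we have thus found a compact connected effective $\R$-divisor $D\neq0$ with zero class. Choose translates $D',D''$ such that the three divisors are disjoint. Let $\vartheta$ be a smooth compactly supported form which differs from $[D']-[D'']$ by $dd^c$ of a compactly supported function. As $\int\vartheta\wedge\omega^{d-1}=0$, the Poincar\'e inequality and the Riesz theorem give a real function $g$, with $dg\in L^2$, such that $\vartheta-dd^cg$ is primitive. This form is closed, hence harmonic. It is $L^2$ by elliptic estimates, and its class is zero, so it vanishes. Therefore $[D']-[D'']=dd^cv$ for a real function $v$.

Near $D$, the function $v$ is pluriharmonic and not constant, and it is constant on $D$. Hence $\partial v=dh$ for a non-constant holomorphic function $h$, defined near $D$ and vanishing on it. Write $\operatorname{div}h=D_1+D_2$, with $D_1$ supported on $D$ and $D_2$ having no component in $D$. Both $\operatorname{div}h$ and $D_1$ have intersection zero with $D\cdot\omega^{d-2}$, so $D_2$ misses $D$. It follows that the level sets of $h$ close to $D$ are compact, which is a contradiction.
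\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
For a cover of a smooth projective surface, $\sH^0$ is the $\ell^2$-space on the set of compact components. Hence, by Theorem \ref{main3}, the compact divisors span a dense subspace of $\sH^2(\tX)$. By Lemma \ref{lemindep}, finitely many orbits $I$ span a subspace of dimension $\dim_G\ell^2(I)=\sum1/|G_Z|$. Taking the supremum over $I$, we get the formula.

By the hard Lefschetz theorem, the compact cycles $Z\cdot\omega$ span a dense subspace of the second $L^2$-homology. If $\tX$ is simply connected, they come from $\pi_2(X)$. Hopf's exact sequence then gives $\bb_2(\pi_1(X))=0$.
\end{proof}

\section{Threefolds Fibered over Surfaces}\label{secfib}

In this section $n=3$ and $\sd(\tX)=2$. Let $f\colon\tX\to\Sigma$ be as in Lemma \ref{lemshaf}, and let $\omega_\Sigma$ be an invariant K\"ahler form. Choose an invariant divisor $D\subset\Sigma$ that contains the critical values of $f$, and set $U=\Sigma\setminus D$. We denote by $I$ and $J$ the sets of compact irreducible components of $f^{-1}(D)$ and of $D$.

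\begin{prop}\label{propsurf}
We have $\bb_2(\tX)=\chi^{(2)}(\Sigma)+\dim_G\ell^2(I)-\dim_G\ell^2(J)$.
\end{prop}

We must show that $R^1f_*\C$ does not contribute. The argument is modeled on the one used for $L^2$ one-forms in \cite{Gr89,ABR}, with a version of the Betti form of Mok \cite{Mo} in place of $i\alpha\wedge\bar\alpha$.

\subsection{Positive Forms of Finite Mass}

Let $\mathcal P$ be either $\sH^{2,0}(\tX)$ or the space of real forms in $\sH^{1,1}(\tX)$, and let $\alpha\in\mathcal P$. The integral of $\alpha$ on a smooth fiber $F$ is independent of $F$ and tends to zero at infinity, so it vanishes. Hence there is a unique smooth function $g$ on $f^{-1}(U)$, with $\int_Fg\,\omega=0$ for all $F$, such that $\alpha'=\alpha+dd^cg$ restricts to zero on the fibers. In type $(2,0)$ we have $g=0$.

Contracting $\alpha'$ with a lift of a tangent vector $v$ of $U$ gives a closed one-form $\tau_\alpha(v)$ on $F$. If $v$ has pure type, then so does $\tau_\alpha(v)$, which is therefore harmonic. In this way we obtain a closed one-form $\tau_\alpha$ on $U$ with values in $R^1f_*\C$.

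A local primitive of $\tau_\alpha$ is holomorphic in type $(2,0)$. In type $(1,1)$ it is real, and its image in $R^1f_*\sO$, which determines it, is holomorphic. In both cases $\tau_\alpha$ is real analytic, and
\begin{equation}\label{unique}
\tau_\alpha\equiv0\quad\mbox{if it vanishes at all points of a germ of real hypersurface.}
\end{equation}

We set $T_\alpha=f_*(\alpha'\wedge\overline{\alpha'})$ in type $(2,0)$, and $T_\alpha=-f_*(\alpha'\wedge\alpha')$ in type $(1,1)$. This is a closed semipositive $(1,1)$-form on $U$. Its value on a vector $v$ of type $(1,0)$ is a positive multiple of $\|\tau_\alpha(v)\|^2+\|\tau_\alpha(\bar v)\|^2$.

\begin{lem}
The mass $\int_UT_\alpha\wedge\omega_\Sigma$ is finite.
\end{lem}

\begin{proof}
In type $(2,0)$, the mass is bounded by a multiple of $\|\alpha\|^2$. In type $(1,1)$, we have
\[
T_\alpha=-f_*(\alpha^2)-dd^ch,\qquad h=\int_Fdg\wedge d^cg\geq0 .
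\]
Let $W\subset\Sigma$ be a ball, let $p\leq0$ be a potential of the positive current $f_*(\omega^2)$ on $W$, and set $\mu=\sup_{f^{-1}(W)}|\alpha|^2$. For a suitable constant $C$, we have $T_\alpha\leq dd^c(C\mu p-h)$ on $W\cap U$. The function $C\mu p-h$ is non-positive, so it extends plurisubharmonically to $W$. At a fixed general point it is bounded below by a multiple of $-\mu$. Hence the mass of $T_\alpha$ on a smaller ball is $O(\mu)$, uniformly over the translates of $W$. The numbers $\mu$ are summable over these translates, by elliptic estimates.
\end{proof}

By the Skoda--El Mir theorem, a closed positive current of finite mass on $U$ extends by zero to a closed current on $\Sigma$.

\begin{lem}\label{lemsquare}
If $T$ is a smooth closed semipositive $(1,1)$-form of finite mass on $U$, then $T\wedge T=0$.
\end{lem}

\begin{proof}
On a uniform cover of $\Sigma$ by balls, choose non-positive potentials of $T$ whose $L^1$-norms are controlled by the local masses. Gluing them with a partition of unity, we get $T=\vartheta+dd^cu$. Here $u\leq0$ is integrable and smooth on $U$, while $\vartheta$ is smooth, closed, bounded and integrable on $\Sigma$. Let $\ell\leq0$ be an invariant function with logarithmic poles along $D$ and $dd^c\ell\geq-C\omega_\Sigma$.

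Take a convex function $\chi$, constant near $-\infty$, with $0\leq\chi'\leq1$. Then $v=\chi(u+\epsilon\ell)$ is smooth and bounded on $\Sigma$, and
\[
dd^cv\;\geq\;\chi'(u+\epsilon\ell)\,(T-\vartheta-C\epsilon\,\omega_\Sigma).
\]
For cut-off functions $\rho_j\nearrow1$ with uniformly bounded $dd^c\rho_j$, we have $\int\rho_j\,T\wedge dd^cv=\int v\,T\wedge dd^c\rho_j\to0$. Letting $\chi'\nearrow1$ and then $\epsilon\to0$, we obtain
\[
\int_UT\wedge T\;\leq\;\int_\Sigma T\wedge\vartheta\;=\;\int_\Sigma\vartheta\wedge\vartheta\;\leq\;0 .
\]
The last inequality holds because every class in $\sH^{1,1}(\Sigma)$ is primitive.
\end{proof}

\begin{lem}\label{lemtau}
We have $\tau_\alpha=0$ for all $\alpha\in\mathcal P$.
\end{lem}

\begin{proof}
Suppose that $T=T_\alpha$ is not zero. For $\beta\in\mathcal P$, Lemma \ref{lemsquare} applies to $T+T_\beta$. Hence on $U_0=\{T\neq0\}$ we have $T_\beta=h_\beta T$, where $h_\beta$ is smooth and $dh_\beta\wedge T=0$.

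If the differentials $dh_\beta$ were pairwise proportional everywhere, all the $h_\beta$ would be constant along a germ of real hypersurface through some point $x\in U_0$. By \eqref{unique}, the condition $\tau_\beta(x)=0$ would then imply $\tau_\beta=0$. So the orthogonal complement of $\ker\tau$ in $\mathcal P$ would be non-zero, invariant and finite dimensional, which is impossible. Thus two of these functions define a map $\Phi\colon U_0\to\R^2$ which is a submersion on some open set $W$. Its fibers in $W$ are complex curves, namely the leaves of $\ker T$.

For a compactly supported smooth function $\xi\geq0$ on $\R^2$, extend $\xi(\Phi)T$ by zero to $U$. This form is locally Lipschitz, because the components of $\Phi$ are quotients of traces with denominator the trace of $T$. Hence it is closed on $U$, and so on $\Sigma$. The push-forward by $\Phi$ of the trace measure of $T$ is finite. Therefore, for almost every $b\in\Phi(W)$, the currents
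\[
r^{-2}\,\xi\big((\Phi-b)/r\big)\,T
\]
have bounded mass as $r\to0$. For $\xi\neq0$, a limit is a closed positive current of finite mass, which on $W$ is a positive combination of the components of $\Phi^{-1}(b)$. By Siu's theorem, each such component lies in a closed curve of finite area in $\Sigma$. This curve is compact, by Lelong's inequality and bounded geometry. Thus compact curves cover a set of positive measure, contrary to Lemma \ref{lemshaf}.
\end{proof}

\subsection{Proof of Proposition \ref{propsurf}}

Define $\pi\colon\sH^2(\tX)\to\sH^2(\Sigma)$ by $\pi(\alpha)=f_*(\omega\wedge\alpha)/\int_F\omega$. It is a left inverse of $f^*$, so
\begin{equation}\label{split}
\bb_2(\tX)\;=\;\bb_2(\Sigma)+\dim_G\ker\pi .
\end{equation}
By \eqref{b1} and the injectivity of $f^*$, we have $\bb_1(\Sigma)=0$. Hence $\bb_2(\Sigma)=\chi^{(2)}(\Sigma)$.

Let $U_1$ be the complement of an invariant regular neighborhood of $D$. By Lemma \ref{lemtau}, every $\alpha\in\sH^2(\tX)$ has the form $f^*\gamma-dd^cg$ on $f^{-1}(U_1)$. The forms $\gamma$ and $d^cg$ are $L^2$, since $U_1/G$ is compact. Integration along the fibers shows that $\gamma$ represents $\pi(\alpha)|_{U_1}$. Thus $\ker\pi$ restricts to zero on $f^{-1}(U_1)$.

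By duality, the second cohomology of the pair $(\tX,f^{-1}(U_1))$ is the space of $\ell^2$ four-cycles on $f^{-1}(D)$, which is $\ell^2(I)$. The weakly exact sequence of the pair gives $\ker\pi\subset\overline{\cl\,\ell^2(I)}$. Finally, $\pi$ maps $\cl\,\ell^2(I)$ onto $\cl\,\ell^2(J)$. By Lemma \ref{lemindep}, applied to $\tX$ and to $\Sigma$, we conclude that $\dim_G\ker\pi=\dim_G\ell^2(I)-\dim_G\ell^2(J)$.\qed

\section{Integrality and Approximation}\label{secproofs}

We prove Theorems \ref{main1} and \ref{main2} together. Throughout, $\tX_i\to\tX$ is a convergent sequence of covers with groups $G_i$, and $1/|G|$ means zero if $G$ is infinite.

\subsection{Degrees at Most Two}

By the weak Lefschetz theorem, or by taking a product with a projective space, we may assume that $n=3$. The remaining Betti numbers of a threefold are then determined by duality and the Euler characteristic.

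If $G$ is finite, then $N$ is finitely generated, so $\tX_i=\tX$ for large $i$ and there is nothing to prove. We therefore assume that $G$ is infinite, so that $|G_i|\to\infty$. Blowing up a smooth connected center preserves $\bb_1$, and it adds $1/|H|$ to $\bb_2$, where $H\subset G$ is the image of the fundamental group of the center. This number lies in $\Lambda(G)$ and is continuous in the cover. So we may use Lemma \ref{lemshaf}.

The fibers of $f$ have bounded diameter. Hence, for large $i$, the local identifications of $\tX_i$ with $\tX$ define a fibration $f_i\colon\tX_i\to\Sigma_i$. It is locally isomorphic to $f$, with the same stabilizers and the same quotient. Likewise, a finite union $I$ of orbits of compact divisors gives such a union $I_i$ in $\tX_i$, with the same stabilizers and the same local intersection numbers. When $\sd(\tX)\geq2$, the intersection matrix of $I$ is injective by Lemma \ref{lemindep}. Thus the rank inequality in \eqref{semi} gives
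\begin{equation}\label{persist}
\liminf\,\dim_{G_i}\overline{\cl\,\ell^2(I_i)}\;\geq\;\dim_G\ell^2(I).
\end{equation}
In this case $\bb_1(\tX)=0$ by \eqref{b1}, and by \eqref{semi} approximation only requires a lower bound for $\bb_2(\tX_i)$.

\medskip\noindent\emph{Case $\sd(\tX)=3$.}
If the finite subgroups of $G$ have bounded order, then the convergent sum in Corollary \ref{maincor} has finitely many terms, so it lies in $\Lambda(G)$. For any $G$, the required lower bound follows from \eqref{persist} by letting $I$ grow.

\medskip\noindent\emph{Case $\sd(\tX)=2$.}
All three terms in Proposition \ref{propsurf} lie in $\Lambda(G)$. Equation \eqref{split} holds for $f_i$ as well, and $\bb_2(\Sigma_i)\geq\chi^{(2)}(\Sigma)-2/|G_i|$. The map $\pi$ for $f_i$ sends $\cl\,\ell^2(I_i)$ into a subspace of dimension at most $\dim_G\ell^2(J)$. Therefore
\[
\bb_2(\tX_i)\;\geq\;\chi^{(2)}(\Sigma)-\frac2{|G_i|}+\dim_{G_i}\overline{\cl\,\ell^2(I_i)}-\dim_G\ell^2(J),
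\]
and we conclude by \eqref{persist}.

\medskip\noindent\emph{Case $\sd(\tX)=1$.}
Choose an invariant triangulation of $\Sigma$ whose vertices include the critical values. The $q$-th row of the first page of the Leray spectral sequence is the $\ell^2$ cellular cochain complex of $R^qf_*\C$. Its Euler characteristic $\chi_q$ lies in $\Lambda(G)$. So does the dimension $\varpi_q$ of the space of $\ell^2$ sections of $R^qf_*\C$ supported on the critical values.

The quotient of $E_2^{0,q}$ by this space embeds in a general stalk. The same is true of the dual of $E_2^{2,q}$, which consists of flat sections of the dual local system. Both spaces thus have von Neumann dimension $O(1/|G|)$, and we find
\[
\bb_k(\tX)\;=\;\varpi_k+\varpi_{k-1}-\chi_{k-1}+O(1/|G|).
\]
The error is zero since $G$ is infinite. The same computation applies to $f_i$, with the same numbers $\varpi_q,\chi_q$ and with error $O(1/|G_i|)$. This completes the proof of Theorem \ref{main1}, and of the first two assertions of Theorem \ref{main2}.\qed

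\subsection{Generically Large Fourfolds and Fivefolds}

Let $n=4$ or $5$, and let $\tX$ be generically large. It suffices to prove the convergence of $\bb_{n-1}$. Indeed, $\bb_3$ of a fivefold equals that of a hyperplane section, and the other degrees follow as before.

Fix $\epsilon>0$. By Theorem \ref{main3}, there is a finite disjoint union $g\colon Z\to X$ of desingularized prime divisors such that $\ker g^*\subset\sH^{n+1}(\tX)$ has dimension less than $\epsilon$. By duality and hard Lefschetz, the map
\[
\phi\colon\sH^{n-3}(\widetilde Z)\longrightarrow\sH^{n+1}(\widetilde Z),\qquad\phi(\gamma)=g^*(\omega\wedge g_*\gamma),
\]
has rank at least $\bb_{n-1}(\tX)-2\epsilon$. For every cover, the corresponding map is induced by one and the same cochain map $\phi_0$ over $\C[\pi_1(X)]$. If $d^j$ are the cellular differentials of $Z$, then
\[
\rk\phi\;=\;\rk\begin{pmatrix}d^{n-3}&0\\ \phi_0&d^{n}\end{pmatrix}-\rk d^{n-3}-\rk d^{n}.
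\]
The first term is lower semicontinuous by \eqref{semi}. By duality on $Z$, the other two are determined by the numbers of cells and the $L^2$-Betti numbers of $\widetilde Z$ in degrees at most $n-3\leq2$. They are therefore continuous, by the previous subsection.

Since the map attached to $\tX_i$ factors through $\sH^{n-1}(\tX_i)$, we obtain
\[
\liminf\,\bb_{n-1}(\tX_i)\;\geq\;\bb_{n-1}(\tX)-2\epsilon .
\]
Together with \eqref{semi}, this completes the proof of Theorem \ref{main2}.\qed

\end{document}
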